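# The Caffarelli–Kohn–Nirenberg theorem for a viscous fluid coupled to a viscoelastic plate

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the three-dimensional Navier–Stokes equations in a domain bounded by a viscoelastic plate which is moved by the fluid. For all finite-energy data we construct, up to the first contact, a weak solution whose singular set, including the part on the moving boundary, has one-dimensional parabolic Hausdorff measure zero. No regularity of the interface beyond the energy class is assumed. The energy does not control the slope of the plate, but we prove that the interface of every weak solution is $C^1$ for positive times. This also holds for curved shells, and it removes the extra geometric hypotheses from the known Ladyzhenskaya–Prodi–Serrin theorem for these systems.

## 1. Introduction

Let $\omega=(\mathbb R/\mathbb Z)^2$ and write $x=(y,z)\in\omega\times\mathbb R$. The fluid fills $\Omega_{\eta(t)}=\{\eta(t,y)<z<1\}$, between a plate and a rigid lid. Let $\mathcal O$ be the space-time fluid domain, and put
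$$w=\partial_t\eta,\qquad N=(\nabla\eta,-1),\qquad L=\partial_t^2-\Delta\partial_t+\Delta^2 .$$
The system is
$$
\begin{aligned}
&\partial_tu+u\cdot\nabla u-\Delta u+\nabla p=f,\qquad \operatorname{div}u=0&&\text{in }\mathcal O,\\
&u=we_3,\qquad L\eta=-e_3\cdot(\nabla u+\nabla u^T-pI)N&&\text{on }z=\eta,\\
&u=0&&\text{on }z=1 .
\end{aligned}\tag{1.1}
$$
By the boundary condition and incompressibility, the force on the plate equals $-p-N\cdot\nabla u_3$. The energy and the dissipation are
$$E=\tfrac12\big(\|u\|_2^2+\|w\|_2^2+\|\Delta\eta\|_2^2\big),\qquad D=\|\nabla u\|_2^2+\|\nabla w\|_2^2 .$$

### Previous results

Let $\mathcal P^k$ be parabolic Hausdorff measure. Following work of Scheffer, Caffarelli, Kohn and Nirenberg [CKN] proved that the interior singular set of a suitable weak solution of the Navier–Stokes equations is $\mathcal P^1$-null. This was extended to flat walls in [Se1] and to fixed $C^2$ walls in [SSS].

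Breit obtained a $\mathcal P^{5/3}$-null singular set for fixed walls of class about $W^{2-1/q,q}$, $q>15/4$ [B1]. He then treated walls with a *prescribed* motion and zero boundary velocity [B2]. There $\eta$ must be continuous in time with values in such a space, and $\partial_t\eta\in L^3W^{1,q_0}$ with $q_0>2$. His motivation was the coupled problem, and he points out that its weak solutions are not known to meet these hypotheses.

Weak solutions of fluid–plate and fluid–shell systems were constructed in [CDEG, G, LR, MS]. Weak–strong uniqueness for plates is proved in [ScS]. Breit, Mensah, Schwarzacher and Su [BMSS] proved a Ladyzhenskaya–Prodi–Serrin theorem under the additional assumption $\eta\in L^\infty C^1$. For shells they obtain uniqueness only among solutions with $\eta\in L^\infty C^{0,1}$, and they pose the removal of this restriction as an open problem. The obstacle is that $H^2(\omega)\not\subset W^{1,\infty}(\omega)$.

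To my knowledge, no partial regularity theorem at the moving boundary was known for the coupled system.

### Results

Let $\bar u$ be the extension of $u$ by $we_3$ below the plate and by $0$ above the lid. A datum $(u_0,w_0,\eta_0)\in L^2\times L^2\times H^2$ is *admissible* if $\int\eta_0=0$, $\max\eta_0<1$ and $\operatorname{div}\bar u_0=0$.

A *weak solution* on $[0,T]$ satisfies $\int_\omega\eta=0$, $\eta<1$, $\operatorname{div}\bar u=0$,
$$\eta\in L^\infty H^2,\qquad w\in L^\infty L^2\cap L^2H^1,\qquad \bar u\in L^\infty L^2_{\rm loc}\cap L^2H^1_{\rm loc},$$
and
$$
\begin{aligned}
\frac d{dt}\Big(\int_{\Omega_\eta}u\cdot\varphi+\int_\omega w\xi\Big)
={}&\int_{\Omega_\eta}u\cdot\partial_t\varphi+(u\otimes u-\nabla u):\nabla\varphi+f\cdot\varphi\\
&+\int_\omega w\,\partial_t\xi-\nabla w\cdot\nabla\xi-\Delta\eta\,\Delta\xi
\end{aligned}\tag{1.2}
$$
for all *test pairs*. These are the smooth $(\varphi,\xi)$ with $\operatorname{div}\varphi=0$, $\varphi=\xi e_3$ near the plate and $\varphi=0$ near the lid. The usual definitions imply this one.

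Test pairs are $L^2$-dense among admissible velocities. To see this, replace $\bar u=(\bar u',\bar u_3)$ by $(\lambda\bar u',\bar u_3)(y,z_*+\lambda(z-z_*))$, where $\max\eta<z_*<1$ and $\lambda\downarrow1$, and mollify; the device is from [CDEG]. Hence $(\bar u,w)$ is weakly continuous in time, and initial values are taken in this sense.

We write $W=(w,\nabla^2\eta)$ throughout. Hölder continuity refers to the parabolic metric.

**Theorem 1.** *Let $(u,\eta)$ be any weak solution with $f\in L^{4/3}(\mathcal O)$.*

*(i) $\nabla\eta$ is continuous on $(0,T]\times\omega$. If $(\eta_0,w_0)\in H^{2+\sigma}\times H^\sigma$ for some $\sigma>0$, it is continuous on $[0,T]\times\omega$.*

*(ii) There is a unique pressure such that (1.1) holds almost everywhere and, locally in time in $(0,T)$,*
$$\partial_tu,\ \nabla^2u,\ p,\ \nabla p\in L^{5/4},\qquad \partial_tW,\ \nabla^2W\in L^{5/4}L^{10/7}.$$

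A weak solution with $f=0$ is *suitable* if
$$
\iint_{\mathcal O}|\nabla u|^2\phi+\iint_\omega (L\eta)\,w\,\phi_0
\le\iint_{\mathcal O}\tfrac12|u|^2\partial_t\phi+\Big(\big(\tfrac12|u|^2+p\big)u-\tfrac12\nabla|u|^2\Big)\cdot\nabla\phi \tag{1.3}
$$
for all $0\le\phi\in C_c^\infty((0,T)\times\omega\times\mathbb R)$ with $\partial_z\phi=0$ near the plate. Here $\phi_0=\phi|_{z=\eta}$. Since $w\in L^5L^{10/3}$, the plate term converges, and mollification gives
$$
\iint (L\eta)w\phi_0=\iint|\nabla w|^2\phi_0-\tfrac12(w^2+|\Delta\eta|^2)\partial_t\phi_0+(w+2\Delta\eta)\nabla w\cdot\nabla\phi_0+w\Delta\eta\,\Delta\phi_0 .\tag{1.4}
$$
Thus (1.3) is the local inequality for the total energy.

A point of $\{0<t<T,\ \eta\le z\le1\}$ is *regular* if $u$ is Hölder continuous in a relative neighbourhood of it. At points of the plate we also require $W$ to be Hölder continuous nearby. The remaining points form the relatively closed *singular set* $\Sigma$. Let $Q_r=(t_0-r^2,t_0+r^2)\times B_r(x_0)$.

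**Theorem 2 (main theorem).** *Let $f=0$.*

*(i) Every admissible datum has a suitable weak solution on an interval $[0,T_*)$, with $E(t)+\int_0^tD\le E(0)$. Either $T_*=\infty$, or the plate touches the lid as $t\to T_*$.*

*(ii) Every suitable weak solution satisfies $\mathcal P^1(\Sigma)=0$. More precisely, $(t_0,x_0)$ is regular if*
$$\limsup_{r\to0}\frac1r\iint_{Q_r\cap\mathcal O}|\nabla u|^2<\varepsilon_*,\tag{1.5}$$
*where $\varepsilon_*>0$ depends only on upper bounds for $E$ and $|\nabla\eta|$ near time $t_0$.*

*(iii) The singular times of a suitable weak solution form a relatively closed $\mathcal H^{1/2}$-null set. On its complement the solution is strong: $\partial_tu,\nabla^2u,\nabla p,\partial_tW,\nabla^2W$ are in $L^2$ locally in time.*

Theorem 1(i) also holds for the curved shells of [B2, BMSS]; see Proposition 3.3. This has the following consequence.

**Corollary 3.** *For $(\eta_0,w_0)\in H^{2+\sigma}\times H^\sigma$, in particular for the data of strong solutions, the hypotheses $\eta\in L^\infty C^1$ and $\eta\in L^\infty C^{0,1}$ in [BMSS, Theorem 1.1 and Corollary 1.2] hold automatically. In that setting, the Serrin condition on the velocity alone gives regularity, and uniqueness among all weak solutions satisfying the energy inequality.*

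Theorem 2 is proved for the flat reference geometry only. All the results use the damping term $-\Delta\partial_t\eta$.

The proof rests on two observations. First, the only critical contribution of the fluid to $\nabla\eta$ is quadratic in $u$, and a Hardy inequality whose constant does not depend on the slope makes it absolutely summable over frequencies. Second, under the Navier–Stokes scaling the force on the plate gains a factor $r$. This makes the decay estimates triangular up to small terms.

## 2. Preliminaries

Let $K$ bound $T$, $\sup E$, $\int_0^TD$ and $\|f\|_{4/3}$, and let $\eta\le1-m$ with $m\in(0,1)$. Sobolev's inequality for $\bar u$ gives $u\in L^2L^6\cap L^{10/3}$. Agmon's inequality $\|g\|_\infty^2\le C\|g\|_2\|g\|_{H^2}$ on $\omega$ gives
$$\|\eta(t)-\eta(t')\|_\infty\le C(\sup E)^{1/2}|t-t'|^{1/2}.\tag{2.1}$$

### Quoted results

Let $W^{2,1}_s$ be the space of $v$ with $v,\nabla v,\nabla^2v,\partial_tv\in L^s$, where $1<s<\infty$.

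**(T1)** [So] On a bounded time interval, the half-space Stokes problem with force $h\in L^s$ and zero initial and boundary values has a solution with $\|v\|_{W_s^{2,1}}+\|\nabla q\|_s\le C\|h\|_s$.

**(T2)** (Seregin; [SS, Theorems 2.2–2.4], [Se2].) Let $v\in W^{2,1}_s$, $q\in L^sW^{1,s}$ solve the Stokes system with force $h$ in the unit backward cylinder, or in the half-cylinder with $v=0$ on the flat part. For $s\le\nu<\infty$,
$$\|v,\nabla v,\nabla^2v,\partial_tv,\nabla q\|_{L^sL^\nu}\le C\big(\|h\|_{L^sL^\nu}+\|v,\nabla v,q\|_s\big),$$
where the left side is taken at radius $1/2$. For $s=5/4$ and $\nu=30$, the left side controls the $C^{3/10}$ norm of $v$.

**(T3)** We have $L=(\partial_t-e^{i\pi/3}\Delta)(\partial_t-e^{-i\pi/3}\Delta)$. By the theory of the heat equation, $L$ is hypoelliptic. Moreover, on $\omega$ or $\mathbb R^2$, the solution of $L\beta=g$ with zero initial data satisfies
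$$\|\partial_t^2\beta,\nabla^2\partial_t\beta,\nabla^4\beta\|_{L^aL^b}\le C\|g\|_{L^aL^b},\qquad 1<a,b<\infty .$$

**(T4)** [BW, ACGG] For a bounded, symmetric, uniformly elliptic VMO matrix on a smooth bounded domain, $H^1$ solutions of the conormal or Robin problem with smooth data lie in $W^{1,a}$ for every $a<\infty$. By duality, a coercive homogeneous problem of this kind has only the zero solution in $W^{1,s}$, $s>1$.

**(T5)** [CKN, Propositions 1 and 2] Consider an interior suitable solution. If $\iint(|u|^3+|u||p|)+\int(\int|p|\,dx)^{5/4}dt$ is small enough on the unit backward cylinder, then $|u|\le C$ at radius $1/2$. If (1.5) holds with a small absolute constant, then $u$ is bounded near the point.

### Flattening

Choose a smooth nonincreasing $\chi(z)$ with $\chi=1$ near $(-\infty,0]$, $\chi=0$ on $[1-m/4,\infty)$ and $|\chi'|\le(1-m/2)^{-1}$. The map $\Phi=(y,z+\chi\eta)$ sends $\Omega_0=\omega\times(0,1)$ onto $\Omega_\eta$. Put
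$$F=\nabla\Phi=I+e_3\otimes\nabla(\chi\eta),\qquad J=\det F=1+\chi'\eta\ge m/2,$$
$$B=F/J,\qquad A=JF^{-1}F^{-T},\qquad G=A^{-1},\qquad \mathbb A_{ij}=J^{-1}A_{ij}G .$$
The Piola transform $\Pi_\eta\psi=(B\psi)\circ\Phi^{-1}$ preserves solenoidality.

Choose a smooth $\Theta(z)$ equal to $1$ for $z\le1-m/4$ and to $0$ near $[1,\infty)$. For $\xi$ of mean zero let
$$\mathcal E\xi=(-\Theta'\nabla\Delta^{-1}\xi,\ \Theta\xi).$$
This field is solenoidal. Since $Be_3=e_3$, we have $\Pi_\eta\mathcal E\xi=\mathcal E\xi$.

The next estimate is known (see [MS] and the introduction of [B2]). We include a proof because we also need it for Galerkin approximations.

**Lemma 2.1.** *The function $W$ is bounded by $C(K,m)$ in $L^\infty L^2\cap L^2H^1$, and hence in $L^4$.*

*Proof.* Let $P$ be a Fourier truncation. Use $\xi=-\Delta P\eta$ and $\varphi=\mathcal E\xi$ in (1.2). Pairs that are only Lipschitz in time are allowed, by mollification. The bracket on the left is bounded, and the last term equals $-\|\nabla\xi\|_2^2$.

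We have $\sup_z\|\nabla\varphi\|_{L^2(\omega)}\le C\|\nabla\xi\|_2$. Ladyzhenskaya's inequality on horizontal planes gives
$$\int_{\min\eta}^1\|\bar u\|_{L^4(\omega)}^2\,dz\le C(1+D^{1/2}).$$
So the terms containing $\nabla\varphi$, and the term $\nabla w\cdot\nabla\xi$, are bounded by $C(1+D^{1/2})\|\nabla\xi\|_2$. Also $\int w\,\partial_t\xi\le D$.

Finally, $\partial_t\varphi=(\Theta'\nabla Pw,-\Theta\Delta Pw)$. The function $g=\int_\eta^1\Theta u_3\,dz$ has $\nabla g=\int_\eta^1\Theta\nabla_yu_3\,dz-w\nabla\eta$, so $\|\nabla g\|_2\le C(1+D^{1/2})$. Integration by parts in $y$ gives $|\int u\cdot\partial_t\varphi|\le C(1+D)$. Integrate in time and remove $P$. ∎

**Lemma 2.2.** *Suppose $(u,\eta)$ lies in the classes above and $W\in L^2H^1$. Then (1.2) holds for all test pairs if and only if it holds for all pairs $(\Pi_\eta\psi+\mathcal E\xi,\xi)$, where $\xi$ is smooth with mean zero and $\psi$ is smooth, solenoidal and supported away from $\partial\Omega_0$.*

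*Proof.* After subtracting $(\mathcal E\xi,\xi)$ we may take $\xi=0$. On either domain, consider the solenoidal fields supported away from the lateral boundary with
$$\varphi\in C_tL^a\ \ (\text{all }a<\infty),\qquad\nabla\varphi\in L^a\ \ (\text{all }a<4),\qquad\partial_t\varphi\in L^a\ \ (\text{all }a<2).$$
We have $\nabla\eta\in C_tL^a$ for all $a<\infty$, $W\in L^4$ and $\nabla W\in L^2$. By the chain rule, $\Pi_\eta$ is a homeomorphism between the two classes. Smooth fields are dense in each class by mollification. The time-integrated form of (1.2) is continuous on the class because $u\in L^{10/3}$. ∎

## 3. The interface is $C^1$

Let $\ell_j=2^{-j}$, and let $\eta_\ell$ be the mollification of $\eta$ in $y$ at scale $\ell$ by a radial kernel.

**Lemma 3.1.** *Let $\eta\in H^2(\omega)$, and let $U\in H^1(\omega\times\mathbb R)$ vanish for $z<\eta$. For $R\ge1$,*
$$\sum_{j\ge1}\ell_j^{-2}\int_{0<z-\eta<R\ell_j}\big(1+|\nabla\eta_{\ell_j}|^2\big)|U|^2\le C(R,\|\eta\|_{H^2})\,\|U\|_{H^1}^2 .$$

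*Proof.* By truncation, upward translation, mollification and Fatou's lemma, we may assume $U\in C_c^\infty(\{z>\eta\})$. Put $\zeta=z-\eta$, $\hat U(y,\zeta)=U(y,\eta+\zeta)$ and
$$H^2=\int\frac{|\nabla\zeta|^2|U|^2}{\zeta^2},\qquad I=\int_0^\infty\|\hat U(\cdot,\zeta)\|_{L^4(\omega)}^2\frac{d\zeta}\zeta .$$
Note that $|\nabla\zeta|^2=1+|\nabla\eta|^2$ and $|\nabla_y\hat U|\le C|\nabla\zeta||\nabla U|$. Applying $W^{1,1}(\omega)\subset L^2(\omega)$ to $|\hat U|^2$ gives $I\le CH\|U\|_{H^1}$.

Next,
$$\operatorname{div}\frac{\nabla\zeta}{\zeta}=-\frac{|\nabla\zeta|^2}{\zeta^2}-\frac{\Delta\eta}{\zeta}.$$
Multiply by $|U|^2$ and integrate to get $H^2\le2H\|\nabla U\|_2+\|\Delta\eta\|_2I$. Hence $H^2+I\le C\|U\|_{H^1}^2$.

Finally, $\|\nabla\eta-\nabla\eta_\ell\|_4^2\le C\ell$ by Ladyzhenskaya's inequality, and $\sum_{R\ell_j>\zeta}\ell_j^{-k}\le C\zeta^{-k}$ for $k=1,2$. So the sum is at most $C(H^2+I)$. ∎

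Let $P_j$ be the Littlewood–Paley projections on $\omega$. Let $\eta_{\rm lin}$ solve $L\eta_{\rm lin}=0$ with data $(\eta_0,w_0)$.

**Proposition 3.2.** *There is $C_1=C_1(K)$ such that, for $n\ge n_0(K,m)$,*
$$\sum_{j\ge n}\sup_{[0,T]\times\omega}|P_j\nabla(\eta-\eta_{\rm lin})|\le C_1\int_0^TD\,dt+C_12^{-n/8}.\tag{3.1}$$

*Proof.* Fix $j$, $\ell=\ell_j$, a point $(t_0,y_0)$ and $i\in\{1,2\}$. For $t\le t_0$ solve
$$\partial_t^2\xi+\Delta\partial_t\xi+\Delta^2\xi=0,\qquad\xi(t_0)=0,\qquad\int_\omega\partial_t\xi(t_0)\,g=P_j\partial_ig(y_0)\ \text{ for all }g .$$
Put $b=\nabla\Delta^{-1}\xi$. Its Fourier coefficients are $\ell^2\sigma(\ell k,(t_0-t)/\ell^2)e^{-2\pi ik\cdot y_0}$. Here $\sigma$ is a fixed smooth function, supported in an annulus in the first variable, whose derivatives of all orders decay exponentially in the second. Poisson summation gives
$$|\partial_t^a\nabla^kb|\le C\ell^{-2a-k}\kappa,\qquad\kappa=e^{-c(t_0-t)/\ell^2}\big(1+|y-y_0|/\ell\big)^{-3}.$$

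The energy bound and Agmon's inequality give, with $R_0=R_0(K)\ge1$,
$$|\eta-\eta_\ell|\le R_0\ell,\qquad|\nabla^2\eta_\ell|+|\partial_t\eta_\ell|+\ell|\partial_t\nabla\eta_\ell|\le C\ell^{-1},\qquad\mu:=1+|\nabla\eta_\ell|\le C\ell^{-1/8}.$$
Let $\vartheta=\vartheta_0((z-\eta_\ell)/\ell)$, where $\vartheta_0$ is smooth, equal to $1$ on $(-\infty,2R_0]$ and to $0$ on $[3R_0,\infty)$. Define
$$\varphi=\big(-b\,\partial_z\vartheta,\ \operatorname{div}_y(\vartheta b)\big).$$
This field is solenoidal and equals $\xi e_3$ near the plate. In the fluid it is supported in the layer $z-\eta\le4R_0\ell$, which misses the lid when $j\ge n_0$. Moreover
$$|\varphi|\le C\mu\ell^{-1}\kappa,\qquad|\nabla\varphi|\le C\mu^2\ell^{-2}\kappa,\qquad|\partial_t\varphi|\le C\mu\ell^{-3}\kappa .\tag{3.2}$$

Insert $(\varphi,\xi)$ in (1.2). The integral over $\omega$ on the right equals $\frac d{dt}\int\eta(\partial_t\xi+\Delta\xi)$. Subtracting the corresponding identity for $\eta_{\rm lin}$ gives
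$$-P_j\partial_i(\eta-\eta_{\rm lin})(t_0,y_0)=\int u_0\cdot\varphi(0)+\int_0^{t_0}\!\!\int u\cdot\partial_t\varphi+(u\otimes u-\nabla u):\nabla\varphi+f\cdot\varphi .$$

On the layer, the norm of $\kappa$ in $L^a_tL^k_x$ is at most $C\ell^{2/a+3/k}$. So the first two terms are $O(\ell^{3/8})$, the viscous term is $O(\ell^{1/4})$, and the force term is $O(\ell^{1/8})$.

In the convective term write $u=U+we_3$. Then
$$\iint w^2|\nabla\varphi|\le C\ell^{-1/4}\,\ell^{-2}\,\ell\,\ell^2=C\ell^{3/4}.$$
What remains is bounded by
$$C\int_0^T\ell^{-2}\int_{0<z-\eta<4R_0\ell}\mu^2|U|^2\,dx\,dt,$$
which does not depend on $(t_0,y_0)$. After a cutoff above the lid, $U=\bar u-we_3$ satisfies $\|U\|_{H^1}^2\le CD$. Sum over $j$ using Lemma 3.1. ∎

**Proof of Theorem 1(i).** Each $P_j\nabla\eta$ is continuous, so (3.1) shows that $\nabla(\eta-\eta_{\rm lin})$ is continuous on $[0,T]\times\omega$. The function $\eta_{\rm lin}$ is smooth for $t>0$. For data in $H^{2+\sigma}\times H^\sigma$ it lies in $C([0,T];H^{2+\sigma})$. ∎

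### Curved shells

In the shell model, the reference boundary is parametrised by a smooth embedding $\gamma:\omega\to\mathbb R^3$ with unit normal $n$, which we orient into the fluid. The map $\Lambda(y,z)=\gamma(y)+zn(y)$ is a diffeomorphism for $|z|<z_0$. The shell is $\Lambda(\{z=\eta\})$ with $\sup|\eta|<z_0$, and $u=wn$ on it.

Weak solutions have finite energy and dissipation. As in [LR], they satisfy (1.2) for solenoidal Lipschitz $\varphi$ with trace $\xi n$, where $\xi\in L^\infty H^2\cap W^{1,\infty}L^2$.

**Proposition 3.3.** *Theorem 1(i) holds for shells.*

*Proof.* Let $\jmath=|\det\nabla\Lambda|$, $a=1/\jmath(y,\eta)$ and $a_0=a(t_0,y_0)$. With $(\varphi,\xi)$ as above, test with
$$\big((\jmath^{-1}\nabla\Lambda\,\varphi)\circ\Lambda^{-1},\ a\xi\big).$$
The first component is solenoidal, has trace $a\xi n$, and obeys (3.2). The fluid terms are therefore estimated as before, using a cutoff of $U=u\circ\Lambda-wn$.

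On the shell write $a\xi=a_0\xi+\xi'$. The first part produces $a_0P_j\partial_i(\eta-\eta_{\rm lin})(t_0,y_0)$, and $a_0$ is bounded below. By (2.1) and $H^2\subset C^{1/2}$, we have $|a-a_0|\kappa\le C\ell^{1/2}\kappa^{1/2}$. Also $\partial_ta,\nabla^2a\in L^\infty L^2$ and $\nabla a\in L^\infty L^4$. Hence
$$\|\xi'(0)\|_2+\|\partial_t\xi'\|_{L^1L^2}+\|\Delta\xi'\|_{L^1L^2}\le C\ell^{1/2}.$$
So $\xi'$ contributes $O(\ell^{1/2})$, which is summable over $j$. ∎

This proves Corollary 3. A force in $L^2$ acting on the structure, as allowed in [BMSS], adds only $O(\|\xi\|_2)=O(\ell)$.

## 4. Pressure and second derivatives

### 4.1 The linear coupled problem

For a time interval $I$, let $\mathbb E_s(I)$ be the Banach space of triples $(v,q,\beta)$ with
$$v\in W_s^{2,1}(I\times\Omega_0),\qquad q\in L^sW^{1,s},\qquad\beta\in L^sW^{4,s}(\omega),\qquad\partial_t\beta\in W^{2,1}_s,$$
such that $\operatorname{div}v=0$, $v=\partial_t\beta\,e_3$ on $z=0$, $v=0$ on $z=1$, and $v,\beta,\partial_t\beta$ vanish initially. Define
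$$\mathcal L(v,q,\beta)=\Big(G\partial_tv-\mathbb A_{ij}\partial_i\partial_jv+\nabla q,\ \ L\beta+\big[q-(\mathbb A_{3j}\partial_jv)_3\big]_{z=0}\Big).$$

**Proposition 4.1.** *There is an absolute constant $\varepsilon_0>0$ with the following property. Suppose that on $I$*
$$|\nabla\eta|\le M,\qquad|\nabla\eta(t,y)-\nabla\eta(t',y')|\le\varepsilon_0\ \text{ whenever }|t-t'|+|y-y'|\le\rho .\tag{4.1}$$
*Let $s\in\{\frac54,\frac43,\frac53,2\}$. If $|I|\le\tau$, then $\mathcal L:\mathbb E_s(I)\to L^s\times L^s$ is invertible and $\|\mathcal L^{-1}\|\le C$. The constants $\tau$ and $C$ depend only on $K,m,M,\rho$.*

It matters in Section 6 that $\varepsilon_0$ does not depend on $M$.

*Proof.* Let $\mathcal L(v,q,\beta)=(h,g)$. Extend the unknowns by zero, and $\eta$ as a constant, to earlier times.

*Step 1: freezing.* Let $F_0,J_0,B_0$ be the values of $F,J,B$ at a point, and put $H=F_0F^{-1}$. With $a=\nabla(\chi\eta)$,
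$$H-I=e_3\otimes\Big(a_0-a-\frac{(a_0-a)_3}{J}\,a\Big).$$
The component $a_3=\chi'\eta$ has a modulus of continuity controlled by $K$ and $m$. Hence $|H-I|\le2\varepsilon_0$ and $|J/J_0-1|\le\varepsilon_0$ on a neighbourhood whose size depends only on $K,m,M,\rho$.

In the variables $X=F_0x$, the solenoidal field $v^0=B_0v$ satisfies
$$\partial_tv^0-HH^T:\nabla_X^2v^0+(J/J_0)HH^T\nabla_Xq=B_0Ah .$$
Near $z=0$ we use $v-\partial_t\beta\,e_3$ in place of $v$. This adds terms bounded by $C(|\partial_t^2\beta|+|\nabla^2\partial_t\beta|)$ to the force.

Let $\mathsf N(Q)$ be the $L^s$ norm of $(\partial_tv^0,\nabla_X^2v^0,\nabla_Xq)$ on the part of a backward cylinder $Q$ lying in the domain. For every $Q$ of radius $r\le1$ in the neighbourhood, (T2) gives
$$\mathsf N(\tfrac18Q)\le C_s\varepsilon_0\mathsf N(Q)+Cr^{-2}\|h,v,\nabla v,q,\partial_t^2\beta,\nabla^2\partial_t\beta\|_s ,$$
where $C_s$ depends only on $s$.

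The first term is absorbed by Simon's covering argument [Si]. One takes the supremum of $r^2\mathsf N(\frac12Q)$ over all such $Q$, and covers $\frac12Q$ by an absolute number of cylinders of radius $r/32$. This works for an absolute $\varepsilon_0$. A finite covering of the domain and (T3) now give
$$\|(v,q,\beta)\|_{\mathbb E_s}\le C\big(\|h,v,\nabla v,q\|_{L^s(I\times\Omega_0)}+\|g,\nabla v,q\|_{L^s(I\times\{z=0\})}\big).\tag{4.2}$$

*Step 2: the pressure is of lower order.* Multiply the fluid equation by $A\nabla\phi$. Use $\int\partial_tv\cdot\nabla\phi=-\int_{z=0}\partial_t^2\beta\,\phi$ and the plate equation. For almost every time and all smooth $\phi$,
$$
\begin{aligned}
\int A\nabla q\cdot\nabla\phi+\int_{z=0}q\phi={}&\int A(h+\mathbb A_{ij}\partial_i\partial_jv)\cdot\nabla\phi\\
&+\int_{z=0}\big(g+(\mathbb A_{3j}\partial_jv)_3+\Delta\partial_t\beta-\Delta^2\beta\big)\phi .
\end{aligned}\tag{4.3}
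$$
We claim that (4.3) implies, for every $\delta>0$,
$$
\begin{aligned}
\|q\|_{L^s(\Omega_0)}+\|q\|_{L^s(z=0)}\le{}&\delta\big(\|q\|_{W^{1,s}}+\|v,\partial_t\beta\|_{W^{2,s}}+\|\beta\|_{W^{4,s}}\big)\\
&+C_\delta\|h,g,v,\partial_t\beta,\beta\|_s .
\end{aligned}\tag{4.4}
$$

Otherwise there is a sequence of time slices, with varying $\eta$, for which the left side equals $1$, the first bracket is bounded and the last norm tends to $0$. The functions $\eta$ are bounded in $H^2\cap W^{1,\infty}$. So along a subsequence the coefficients converge boundedly almost everywhere, both in $\Omega_0$ and on $z=0$.

The right side of (4.3) then tends to $0$, and the weak limit of $q$ solves the homogeneous Robin problem. The limit matrix is in VMO because $H^1(\omega)\subset\mathrm{VMO}$. By (T4) the limit is zero. This contradicts the compactness of the embedding and of the trace, and proves (4.4).

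*Step 3: conclusion.* Insert (4.4) in (4.2), and interpolate $\nabla v$ and its trace between $W^{2,s}$ and $L^s$. Since $\|v,\partial_t\beta,\beta\|_s\le C|I|\,\|(v,q,\beta)\|_{\mathbb E_s}$, we obtain the a priori estimate for small $|I|$.

This estimate is uniform along $\lambda\eta$, $0\le\lambda\le1$. By the method of continuity, it remains to show that $\mathcal L$ has dense range when $\eta=0$.

In that case, let $(h,g)$ be smooth and vanish near the initial time. The linear Galerkin method gives a finite-energy solution. The problem is invariant under translations in $(t,y)$, so all $(t,y)$-derivatives of the solution have finite energy. Stationary Stokes regularity gives $v\in L^2H^2$ and $q\in L^2H^1$, and the mean of the plate equation fixes the additive function of time in $q$. The solution thus lies in $\mathbb E_2\subset\mathbb E_s$. ∎

We also need a bound for lower-order terms. Let $1<s<2$, let $k_0,k_1$ depend only on $(t,y)$, and let $v$ vanish initially. Then, uniformly for $|I|\le1$,
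$$\|k_1\nabla v\|_s+\|k_0v\|_s\le C\big(\|k_1\|_{L^4(I\times\omega)}+\|k_0\|_{L^2(I\times\omega)}\big)\|v\|_{W^{2,1}_s}.\tag{4.5}$$
Indeed, at a fixed time, the Sobolev inequalities on horizontal planes bound the two terms by $C\|k_1\|_4\|v\|_{W^{1,s}}^{1/2}\|v\|_{W^{2,s}}^{1/2}$ and $C\|k_0\|_2\|v\|_{W^{1,s}}$. Now use Hölder's inequality in time and the embedding
$$W^{2,1}_s\subset H^{1/2,s}(I;W^{1,s})\subset L^a(I;W^{1,s}),\qquad \tfrac1a=\tfrac1s-\tfrac12 .$$

### 4.2 Weak solutions have second derivatives

Write $\tilde u=u\circ\Phi=Bv$, $V=v-\chi we_3$ and $q=p\circ\Phi$. The flattened equations are
$$
\begin{aligned}
&J\partial_t\tilde u+V\cdot\nabla\tilde u-\partial_i(A_{ij}\partial_j\tilde u)+JF^{-T}\nabla q=Jf\circ\Phi,\\
&L\eta=\big[-q+A_{3j}\partial_j\tilde u_3\big]_{z=0}.
\end{aligned}\tag{4.6}
$$

**Proposition 4.2.** *Every weak solution with $f\in L^{4/3}$ solves (4.6) with $v,W\in W_s^{2,1}$ and $q\in L^sW^{1,s}$, locally in time, for $s=5/4$. One may take $s=4/3$ if $u\in L^4$. One may take $s=2$ on time intervals where $f=0$ and $u,W$ are bounded.*

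*If (4.1) holds on $[a,b]$, then for $s=5/4$ these norms on $I'\Subset(a,b)$ are bounded in terms of $K,m,M,\rho$ and the intervals.*

*Proof.* By Theorem 1(i), condition (4.1) holds with some $M,\rho$ on each compact subinterval of $(0,T)$. We work on such an interval.

*Step 1: the flattened weak form.* Put
$$
\begin{aligned}
\mathfrak a(v,\beta;\psi,\xi)={}&\iint_{\Omega_0}-v\cdot\partial_t(G\psi)+\mathbb A_{ij}\partial_jv\cdot\partial_i\psi\\
&+\iint_\omega-\partial_t\beta\,\partial_t\xi+\nabla\partial_t\beta\cdot\nabla\xi+\Delta\beta\,\Delta\xi .
\end{aligned}
$$
Use in (1.2) the pairs of Lemma 2.2, written as $(\Pi_\eta\psi,\xi)$, with compact support in time. A change of variables and integration by parts give
$$\mathfrak a(v,\eta;\psi,\xi)=\iint \mathcal R\cdot\psi,\tag{4.7}$$
$$\mathcal R=B^T\big(Jf\circ\Phi-V\cdot\nabla\tilde u-J(\partial_tB)v\big)+\partial_i\big(A_{ij}B^T(\partial_jB)v\big)-A_{ij}(\partial_iB)^T\partial_j\tilde u .$$
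There are no boundary terms, because $V$ and $(\partial_jB)v$ vanish on $\partial\Omega_0$. Near $z=0$ the latter involves only the horizontal components of $v$.

We have $v\in L^{10/3}$, $\nabla v\in L^{5/3}$ and
$$|\mathcal R|+|\nabla\mathbb A||\nabla v|\le C|f\circ\Phi|+C(1+|\tilde u|+|W|)(1+|\nabla\tilde u|+|\nabla W|+|W|^2).\tag{4.8}$$
The last factor is in $L^2$ by Lemma 2.1. So the right side is in $L^s$ in each of the three cases.

Identity (4.7) extends to all $\psi,\xi\in W^{2,1}_{5/3}$ that vanish at the ends of the time interval, with $\psi$ solenoidal and having boundary values $\xi e_3$ and $0$. Indeed, both sides are continuous in these norms, since $\psi\in L^5$ and $\nabla\psi\in L^{5/2}$. After mollification in $(t,y)$, the field $\psi-\mathcal E\xi$ lies in $C^1_tW_0^{1,3}$, where it can be approximated by smooth compactly supported solenoidal fields.

*Step 2: duality.* Let $\vartheta(t)$ be smooth and vanish near the left end of a short interval $I$. Put
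$$\hat v=\vartheta v+\vartheta'\mathcal E\eta,\qquad\hat\beta=\vartheta\eta .$$
Then $\hat v=\partial_t\hat\beta\,e_3$ on $z=0$. For test functions vanishing at the right end of $I$,
$$\mathfrak a(\hat v,\hat\beta;\psi,\xi)=\iint h\cdot\psi+\iint g\xi,\qquad\text{with }h-\vartheta\mathcal R\in L^2,\ g\in L^2 .\tag{4.9}$$

The strong form of (4.9) is $\mathcal L$ perturbed by $-(\partial_i\mathbb A_{ij})\partial_jv$. Its adjoint problem, with $\xi=-\partial_t\alpha$ and zero final data, is
$$
\begin{aligned}
&-\partial_t(G\psi)-\partial_i(\mathbb A_{ij}\partial_j\psi)+\nabla\pi=h^*,\\
&-\partial_t\xi-\Delta\xi+\Delta^2\alpha+\big[\pi-(\mathbb A_{3j}\partial_j\psi)_3\big]_{z=0}=0 .
\end{aligned}
$$
After time reversal this is $\mathcal L$ with perturbations bounded by $|\nabla\mathbb A||\nabla\psi|+|\partial_tG||\psi|$.

We have $|\nabla\mathbb A|\le C(1+|W|)$ and $|\partial_tG|\le C(|W|+|\nabla W|)$. By (4.5) and Proposition 4.1, if $I$ is short enough, the direct problem is solvable in $\mathbb E_{5/4}$ and the reversed adjoint problem is solvable in $\mathbb E_{5/3}$.

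Let $(v^d,\beta^d)$ be the difference between $(\hat v,\hat\beta)$ and the strong solution. By the parabolic Sobolev embedding,
$$v^d,\ \partial_t\beta^d,\ \nabla^2\beta^d\in L^{5/2},\qquad\nabla v^d,\ \nabla\partial_t\beta^d\in L^{5/3}.$$
These exponents are dual to those of the adjoint solution. Testing with it and integrating by parts gives
$$0=\mathfrak a(v^d,\beta^d;\psi,\xi)=\iint v^d\cdot h^*\qquad\text{for all }h^*\in L^{5/3}.$$
So $v^d=0$, and hence $\beta^d=0$. Where $\vartheta=1$, the strong equations are equivalent to (4.6). These equations determine $q$ uniquely, so the local pressures agree.

*Step 3: bounds.* Now take any $I$ of length at most $\tau$. We know that $(\hat v,\vartheta q,\hat\beta)\in\mathbb E_{5/4}(I)$. Its image under $\mathcal L$ consists of terms bounded by (4.8) and terms bounded in $L^2$ by $C(K,m,M,\vartheta)$. Proposition 4.1 gives the stated bound. Solvability in $\mathbb E_s$ and uniqueness in $\mathbb E_{5/4}$ give the higher exponents. ∎

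**Proof of Theorem 1(ii).** The chain rule transfers these bounds to $u$ and $p$; the additional terms are bounded by the right side of (4.8). The trace embedding $W^{1,5/4}(\Omega_0)\to L^{10/7}(\omega)$ gives $L\eta\in L^{5/4}_{\rm loc}L^{10/7}$. Apply (T3) to $\vartheta\eta$. ∎

It follows that, for positive times, (1.2) also holds without the condition $\operatorname{div}\varphi=0$, if $\int p\operatorname{div}\varphi$ is added on the right. This extended identity characterises $p$.

## 5. Partial regularity

Let $(u,\eta)$ be suitable. Fix a compact time interval in $(0,T)$ on which $|\nabla\eta|\le M$. Let $o(r)$ be the largest oscillation of $\nabla\eta$ on parabolic cylinders of radius $r$ in this interval. By Theorem 1, $o(r)\to0$ as $r\to0$.

### 5.1 The decay estimates

Near $z=0$ we have $J=1$ and $F=I+e_3\otimes\nabla\eta$. Also $\tilde u=FV+we_3$, $\operatorname{div}V=0$, and $V=0$ on $z=0$. From (4.6),
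$$
\begin{aligned}
|\partial_tV-A:\nabla^2V+A\nabla q|\le{}& C\big(|\partial_tw|+|\nabla^2w|\big)\\
&+C(|\tilde u|+|W|)\big(|\nabla\tilde u|+|\nabla W|+|W|^2\big),
\end{aligned}\tag{5.1}
$$
$$L\eta=S,\qquad|S+q|\le C(|\nabla V|+|\nabla w|)\quad\text{on }z=0,\tag{5.2}$$
where $S$ denotes the fluid force on the plate and $C=C(M)$.

For a centre $(t_0,y_0)$ let $Z'_r=(t_0-r^2,t_0+r^2)\times B_r(y_0)$ and $Z_r=Z_r'\times(0,r)$. Define
$$
\begin{aligned}
\mathsf E(r)&=r^{-1/2}\big(\|\tilde u\|_{L^\infty L^2(Z_r)}+\|\nabla\tilde u\|_{L^2(Z_r)}\big),\\
\mathsf X(r)&=r^{-1}\|\partial_tV,\nabla^2V,\nabla q\|_{L^{5/4}(Z_r)}+r^{-2}\|\nabla V\|_{L^{5/4}(Z_r)},\\
\mathsf P(r)&=\|W\|_{L^\infty L^2(Z_r')}+\|\nabla W\|_{L^2(Z_r')},\\
\mathsf Y(r)&=\|\partial_tW,\nabla^2W\|_{L^{5/4}L^{10/7}(Z_r')},\\
\delta(r)&=r^{-1/2}\|\nabla\tilde u\|_{L^2(Z_r)}+\|W\|_{L^4(Z_r')}+\|\nabla W\|_{L^2(Z_r')}.
\end{aligned}
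$$
These are finite by Section 4, and $\delta\le C(\mathsf E+\mathsf P)$.

**Lemma 5.1.** *Let $r$ be small, $\delta(r)\le1$ and $\theta\le\theta_0(M)$. With all quantities on the right evaluated at $r$,*
$$
\begin{aligned}
\mathsf Y(\theta r)&\le C\theta^{7/5}\mathsf Y+Cr(\mathsf X+\mathsf P),&&\text{(a)}\\
\mathsf P(\theta r)&\le C\theta\,\mathsf P+C\mathsf Y,&&\text{(b)}\\
\mathsf X(\theta r)&\le C\theta^{13/10}\mathsf X+C_\theta\big(\mathsf Y+o\,\mathsf X+\delta(\mathsf E+\mathsf P)\big),&&\text{(c)}\\
\mathsf E(\theta r)&\le\theta\,\mathsf E+C_\theta\big(\mathsf X+\mathsf P+\delta^{1/2}\mathsf E\big).&&\text{(d)}
\end{aligned}
$$
*Here $C=C(M)$ and $C_\theta=C(M,\theta)$.*

*Proof.* Rescale $Z_r$ parabolically to $Z_1$. Multiply $\tilde u,V,W$ by $r$, multiply $q,S$ by $r^2$, and multiply $\eta$ by $r^{-1}$. The five quantities, the slope, (5.1) and the bound in (5.2) are unchanged. The plate equation becomes
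$$L\eta=rS .$$
Let $c(t)$ be the spatial mean of $q$ in $Z_1$. The Sobolev and trace inequalities give
$$\|q-c\|_{L^{5/4}L^2(Z_1)}\le C\mathsf X,\qquad\|S+c\|_{L^{5/4}L^{10/7}(Z_1')}\le C(\mathsf X+\mathsf P).\tag{5.3}$$

(a) Split $\eta=\eta_1+\eta_2+\eta_3$. Here $L\eta_1=r(S+c)1_{Z_1'}$ on $\mathbb R^2$ with zero initial data, and $\eta_2=\eta_2(t)$ satisfies $\eta_2''=-rc$. Thus $L\eta_3=0$ in $Z_1'$.

By (T3) and (5.3), $\eta_1$ contributes at most $Cr(\mathsf X+\mathsf P)$ to $\mathsf Y(\theta)$. Put $\mathsf Y_1=\mathsf Y+r(\mathsf X+\mathsf P)$. The plate equation gives $\|rc\|_{5/4}\le C\mathsf Y_1$. Since $\eta_2$ does not depend on $y$, it contributes at most $C\theta^{7/5}\mathsf Y_1$.

The top-order derivatives of $\eta_3$ are annihilated by $L$. By hypoellipticity they are bounded by $C\mathsf Y_1$ on $Z'_{1/2}$, and they contribute at most $C\theta^3\mathsf Y_1$.

(b) Let $W_1$ solve the heat equation on $\mathbb R^2$ with zero initial data and source $1_{Z'_1}(\partial_t-\Delta)W$. The energy space $L^\infty L^2\cap L^2H^1$ embeds in $L^5L^{10/3}$, the dual of $L^{5/4}L^{10/7}$. So the energy norm of $W_1$ is at most $C\mathsf Y$. The caloric function $W-W_1$ and its gradient are bounded by $C(\mathsf P+\mathsf Y)$ on $Z_{1/2}'$. This gives (b).

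(c) We use the splitting of Seregin [Se1]. Let $A_0,F_0$ be the values at the centre, and put $h=\partial_tV-A_0:\nabla^2V+A_0\nabla q$. Since $\|\tilde u\|_{10/3}\le C\mathsf E$ and $\delta\le1$, (5.1) gives
$$\|h\|_{L^{5/4}(Z_1)}\le C\big(\mathsf Y+o\,\mathsf X+\delta(\mathsf E+\mathsf P)\big).$$
The substitution $X=F_0x$, $V\mapsto F_0V$ turns the frozen system into the Stokes system in a half-space. Let $(V_1,q_1)$ be the solution from (T1) with force $h1_{Z_1}$. It contributes at most $C\theta^{-2}\|h\|_{5/4}$.

Apply (T2) to $(V_2,q_2)=(V-V_1,q-q_1)$, after subtracting the spatial mean of $q_2$. With $\mathsf X_1=\mathsf X+\|h\|_{5/4}$,
$$\|\partial_tV_2,\nabla^2V_2,\nabla q_2\|_{L^{5/4}L^{30}(Z_{\theta_0})}+\|V_2\|_{C^{3/10}(Z_{\theta_0})}\le C\mathsf X_1 .$$
Hölder's inequality in space, and the condition $V_2=0$ on $z=0$, now give
$$\theta^{-1}\|\partial_tV_2,\nabla^2V_2,\nabla q_2\|_{L^{5/4}(Z_\theta)}+\theta^{-3}\|V_2\|_{L^{5/4}(Z_\theta)}\le C\theta^{13/10}\mathsf X_1 .$$
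Interpolation gives the same bound for $\theta^{-2}\|\nabla V_2\|_{L^{5/4}(Z_\theta)}$.

(d) Let $\phi$ be the square of a smooth cutoff for $Z_1$, equal to $1$ on $Z_{1/2}$ and independent of $z$ near $z=0$. We may use $\phi(t,y,z-\eta)$ in (1.3). To justify this, replace $\eta$ in the argument by smooth approximations converging in $C_tC^1$, whose time derivatives converge in $L^4$. For almost every $t$, with time integrals up to $t$,
$$
\begin{aligned}
\tfrac12\int|\tilde u|^2\phi\,(t)+\iint\phi\,A_{ij}\partial_i\tilde u\cdot\partial_j\tilde u\le{}&\iint\tfrac12|\tilde u|^2(\partial_t\phi+V\cdot\nabla\phi)-\tfrac12A\nabla|\tilde u|^2\cdot\nabla\phi\\
&+\iint q\,v\cdot\nabla\phi-\iint_{z=0}Sw\phi .
\end{aligned}
$$
Since $\int v\cdot\nabla\phi=-\int_{z=0}w\phi$, we may replace $(q,S)$ by $(q-c,S+c)$. By Young's inequality and (5.3),
$$\mathsf E(\tfrac12)^2\le C\big(\|\tilde u\|_2^2+\|\tilde u\|_3^3+\|w\|_3^3+\mathsf X\mathsf E+(\mathsf X+\mathsf P)\mathsf P\big).$$

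The embedding $W^{2,1}_{5/4}\subset L^2$, applied to $V$, gives $\|\tilde u\|_2\le C(\mathsf X+\mathsf P)$. The field $\tilde u-we_3$ vanishes on $z=0$, so
$$\|\tilde u-we_3\|_3^2\le C(\mathsf E+\mathsf P)\,\delta .$$
Also $\|w\|_3\le C\delta$. Because $\delta\le C(\mathsf E+\mathsf P)$, the cubic terms are at most $C\delta(\mathsf E+\mathsf P)^2$. Finally use $\mathsf E(\theta)\le\theta^{-1/2}\mathsf E(\frac12)$, and apply Young's inequality to $(\mathsf X\mathsf E)^{1/2}$. ∎

### 5.2 Proof of Theorem 2(ii) and (iii)

*Step 1: iteration.* Fix $\theta$ with $C\theta\le\frac14\theta^{3/4}$ and $C\theta^{13/10}\le\frac14\theta^{5/4}$, where $C\ge1$ is the constant of Lemma 5.1. For $0<\lambda<1$ put
$$\Psi=\mathsf Y+\lambda(\mathsf P+\mathsf X)+\lambda^2\mathsf E .$$
The lemma gives
$$\Psi(\theta r)\le\Big(\tfrac14\theta^{3/4}+C_\theta\lambda+C_\theta\lambda^{-2}\big(r+o(r)+\delta(r)^{1/2}\big)\Big)\Psi(r).$$
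Fix $\lambda$ small, and then $\varepsilon_1=\varepsilon_1(M)$ and $r_0$ small. We obtain
$$\Psi(\theta r)\le\theta^{3/4}\Psi(r)\qquad\text{whenever }r\le r_0\text{ and }\delta(r)\le\varepsilon_1 .\tag{5.4}$$
Also $\delta\le C_2\Psi$ with $C_2=C_2(M)$.

Suppose (1.5) holds at a point of the plate. By (2.1) and the slope bound, $\Phi(Z_r)\subset Q_{Cr}$. The plate terms in $\delta(r)$ tend to zero by Lemma 2.1. So if $\varepsilon_*$ is small enough, then $\delta(r)\le\varepsilon_1$ for all small $r$.

By (5.4) there is $r_1\le r_0$ with $\Psi(2r_1)\le\varepsilon_1/(4C_2)$. At every nearby centre we then have $\Psi(r_1)\le\varepsilon_1/C_2$. Induction with (5.4) gives
$$\Psi(r)\le Cr^{3/4}\qquad(r\le r_1),$$
uniformly over these centres. From here on, constants may depend on $r_1$.

*Step 2: improved decay.* Inequality (a) now reads $\mathsf Y(\theta r)\le\frac14\theta^{5/4}\mathsf Y(r)+Cr^{7/4}$. Hence $\mathsf Y(r)\le Cr^{5/4}$.

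Since $\delta(\mathsf E+\mathsf P)\le Cr^{3/2}$, inequality (c) gives $\mathsf X(\theta r)\le\frac12\theta^{5/4}\mathsf X(r)+Cr^{5/4}$ for small $r$. Therefore
$$\mathsf X(r)+\mathsf Y(r)\le Cr^{5/4}.\tag{5.5}$$

*Step 3: Hölder continuity.* By the parabolic Poincaré inequality, $W$ differs in mean on $Z_r'$ from an affine function of $y$ by at most $Cr^{-1}\mathsf Y(r)\le Cr^{1/4}$. Campanato's theorem gives $W\in C^{1/4}$ near the point.

Now take a nearby fluid point $(t,y,\eta(t,y)+d)$ with $d$ small. Rescale with centre $(t,y)$ and $r=2d$. Let $u^*$ be the rescaled velocity minus the constant value of $we_3$ at the centre.

In the rescaled variables $|\nabla F|\le Cr$ and $\operatorname{osc}w\le Cr^{5/4}$. By (5.5) and interpolation, $\|\nabla w\|_{5/4}\le Cr^{5/4}$. The set $\Phi(Z_1)$ contains an interior cylinder of fixed radius about our point. On that cylinder
$$\|u^*,\nabla u^*\|_{5/4}+\|p-c\|_{L^{5/4}L^2}\le Cr^{5/4},\qquad\|u\|_{L^\infty L^2}+\|\nabla u\|_2\le Cr^{3/4}.$$

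By (T5), $|u|\le C$ on a smaller cylinder. There $u^*$ solves the Stokes system with force $-u\cdot\nabla u^*$. Apply (T2) on shrinking cylinders with $\nu=\frac54,\frac{15}7,\frac{15}2,30$, using Sobolev's inequality between the steps. This gives $\|u^*\|_{C^{1/4}}\le Cr^{5/4}$.

In the original variables, on a cylinder of radius comparable to $d$,
$$|u-w(t,y)e_3|\le Cd^{1/4},\qquad[u]_{C^{1/4}}\le C .$$
Together with $w\in C^{1/4}$, this proves that $u\in C^{1/4}$ up to the plate. The point is regular.

*Step 4: the other points.* At the lid the same proof applies with $F=I$ and $W=0$, omitting (a) and (b). At an interior point, (T5) gives boundedness, and the bootstrap of Step 3 gives Hölder continuity. So (1.5) implies regularity everywhere.

At each singular point, $\limsup r^{-1}\iint_{Q_r\cap\mathcal O}|\nabla u|^2$ is therefore positive. Since $|\nabla u|^2$ is integrable, the Vitali covering argument of [CKN, §6] gives $\mathcal P^1(\Sigma)=0$. This proves (ii).

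The projection of $\Sigma$ to the time axis is relatively closed and $\mathcal H^{1/2}$-null. On compact intervals disjoint from it, $u$ and $W$ are bounded. Proposition 4.2 with $s=2$ proves (iii). ∎

## 6. Existence of suitable weak solutions

We approximate with the force $f=-\varepsilon|u|^2u$, $0<\varepsilon\le1$. It leaves the geometry and the coupling unchanged, and it puts $u$ in Lions' class $L^4$ for the energy equality. Let $m=(1-\max\eta_0)/2$ and $E_0=E(0)$.

*Step 1: Galerkin approximation.* Choose smooth compactly supported solenoidal fields $\psi_k$ on $\Omega_0$ whose span is $C^1$-dense among such fields. Let $X_n$ be spanned by the pairs $(\psi_k,0)$, $k\le n$, and $(\mathcal E\xi,\xi)$, where $\xi$ is a mean-zero trigonometric polynomial of degree at most $n$.

We seek $(v_n,\partial_t\eta_n)(t)\in X_n$ such that $u_n=\Pi_{\eta_n}v_n$ satisfies (1.2) for all $(\Pi_{\eta_n}\psi,\xi)$ with $(\psi,\xi)\in X_n$. Let $\eta_n(0)$ be the Fourier truncation of $\eta_0$. Let the initial velocity be the orthogonal projection of $(\bar u_0,w_0)$ onto these pairs in $L^2(\Omega_{\eta_n(0)})\times L^2(\omega)$.

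This is an ordinary differential equation with a positive definite mass matrix. Testing with the solution and using Reynolds' transport formula gives
$$E_n(t)+\int_0^t\big(D_n+\varepsilon\|u_n\|_4^4\big)=E_n(0),\qquad\limsup_n E_n(0)\le E_0 .$$
By (2.1), the solution exists with $\eta_n\le1-m$ on an interval $[0,T_0]$ independent of $\varepsilon$ and of large $n$. The forces satisfy $\|f_n\|_{4/3}\le C\varepsilon^{1/4}$. The test pair in Lemma 2.1 belongs to $X_n$, so that lemma holds uniformly.

*Step 2: compactness.* Pass to weak limits along a subsequence. By the Aubin–Lions lemma, $\eta_n\to\eta$ in $L^2H^2$ and in $C_tW^{1,a}$ for all $a<\infty$. By Lemma 2.1, $\nabla^2\eta_n\to\nabla^2\eta$ in $L^3$.

Let $\mathcal V$ be the space of $(\psi,\xi)\in W^{1,3/2}(\Omega_0)\times H^1(\omega)$ with $\psi$ solenoidal and with boundary values $\xi e_3$ and $0$. The union of the $X_n$ is dense in $\mathcal V$. The formula
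$$v=(J\tilde u',\ \tilde u_3-\chi\nabla\eta\cdot\tilde u')$$
shows that $(v_n,w_n)$ is bounded in $L^2\mathcal V$.

The momenta $(G_nv_n,w_n)=(F_n^T\tilde u_n,w_n)$ are bounded in $L^\infty(L^{5/3}\times L^2)$, and $L^{5/3}\times L^2$ maps compactly into $\mathcal V^*$.

Fix $(\psi,\xi)\in X_k$ and put $\varphi_n=\Pi_{\eta_n}\psi$. Then $\varphi_n$ is bounded in $L^\infty L^4$, $\nabla\varphi_n$ in $L^\infty L^2$, and $\partial_t\varphi_n$ in $L^2$. So the right side of (1.2) is bounded in $L^{4/3}(0,T_0)$. By the Arzelà–Ascoli theorem, the momenta converge in $C_t\mathcal V^*$ to $(Gv,w)$. Hence
$$\int\big(\|u_n\|_2^2+\|w_n\|_2^2\big)dt=\int\big\langle(G_nv_n,w_n),(v_n,w_n)\big\rangle dt\ \longrightarrow\ \int\big(\|u\|_2^2+\|w\|_2^2\big)dt .$$
Thus $w_n\to w$ in $L^2$, and $u_n\to u$ (extended by zero) in $L^2$. By interpolation, $u_n\to u$ in $L^3$ and in $L^5L^2$.

Moreover $\nabla\varphi_n$ converges strongly in $L^3$, $\partial_t\varphi_n$ converges weakly in $L^2$, and $|u_n|^2u_n\rightharpoonup|u|^2u$ in $L^{4/3}$. We can therefore pass to the limit in (1.2). By Lemma 2.2 we obtain a weak solution $(u_\varepsilon,\eta_\varepsilon)$ of the damped problem with the given datum. It satisfies the energy inequality, and $u_\varepsilon\in L^4$.

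The same compactness argument applies as $\varepsilon\to0$. It yields a weak solution $(u,\eta)$ with $f=0$, and along a subsequence $E_\varepsilon(t)\to E(t)$ for almost every $t$. By weak continuity, $E(t)+\int_0^tD\le E_0$ for every $t$. Hence $E(t)\to E_0$ as $t\downarrow0$, and the datum is attained strongly.

*Step 3: suitability for a short time.* Proposition 4.2 applies to $u_\varepsilon$ with $s=4/3$. We may therefore multiply (4.6) by $(u_\varepsilon\phi)\circ\Phi\in L^4$ and integrate by parts. Dropping the nonnegative damping term gives (1.3) for $u_\varepsilon$.

To pass to the limit we need uniform pressure bounds. Choose $t_1>0$ with $E_\varepsilon(t_1)\to E(t_1)$ and $C_1(E_0-E(t_1))<\varepsilon_0/4$. For small $\varepsilon$, the energy inequality gives
$$C_1\int_0^{t_1}D_\varepsilon<\varepsilon_0/4 .$$
By (3.1), there is $n$ independent of $\varepsilon$ such that the frequencies $j\ge n$ of $\nabla(\eta_\varepsilon-\eta_{\rm lin})$ sum to at most $\varepsilon_0/3$ on $[0,t_1]$. The lower frequencies are uniformly bounded and equicontinuous, and $\eta_{\rm lin}$ is smooth for $t>0$.

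So on each interval $[a,t_1]$ with $a>0$, condition (4.1) holds with $M,\rho$ independent of $\varepsilon$. By Proposition 4.2, $p_\varepsilon$ is bounded in $L^{5/4}_{\rm loc}(0,t_1;L^2)$. Its weak limit is $p$, by the characterisation at the end of Section 4.

A function $\phi$ that is admissible for $\eta$ is admissible for $\eta_\varepsilon$ when $\varepsilon$ is small, with the same $\phi_0$. Write the plate term as in (1.4). The two dissipation terms are weakly lower semicontinuous, and all other terms converge by Step 2. So $(u,\eta)$ is suitable on $(0,t_1)$.

*Step 4: continuation.* Order by extension the suitable solutions on half-open intervals that have the given datum and satisfy the energy inequality. By Zorn's lemma there is a maximal one, on $[0,T_*)$.

Suppose $T_*<\infty$. By (2.1), $\eta(t)$ has a uniform limit as $t\to T_*$. Suppose this limit does not touch the lid. Then the solution extends weakly continuously to $T_*$, and its value there is an admissible datum. Restart from this datum using Steps 1–3. The concatenation is a weak solution satisfying the energy inequality, so Theorem 1 applies across $T_*$.

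It remains to check (1.3) across $T_*$. Put
$$e_\phi(t)=\tfrac12\int|u|^2\phi+\tfrac12\int(w^2+|\Delta\eta|^2)\phi_0 .$$
Use (1.3) and (1.4) with $\phi$ multiplied by a time cutoff that vanishes near $T_*$, and shrink the excluded interval. The additional term on the right is an average of $e_\phi$ just after $T_*$ minus an average of $e_\phi$ just before $T_*$.

The first average tends to $e_\phi(T_*)$, because the new datum is attained strongly. The second has lower limit at least $e_\phi(T_*)$, by weak lower semicontinuity. So (1.3) holds across $T_*$, which contradicts maximality. This proves Theorem 2(i). ∎
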